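\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Hom}{\operatorname{Hom}^{\bullet}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\BS}{\operatorname{BS}}
\newcommand{\la}{\mathbf{a}}
\newcommand{\ud}{\underline{d}}

\begin{document}

\title[Crossing numbers of sums and cables]{Crossing numbers of connected sums and cables of twist positive knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The crossing number is conjectured to be additive under connected sum, and to grow by a factor of at least $p^2$ under $(p,q)$--cabling. Additivity is known for alternating knots and, by an unrelated method, for torus knots. We prove it for sums in which both kinds of summands occur. More generally, each summand may be an adequate knot, a twist positive knot, or the mirror image of one. We also prove the cabling inequality for all twist positive knots, which include the torus knots and the Lorenz knots, and we determine which of their cables are braid positive.
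\end{abstract}

\maketitle

\section{Introduction}
The {\it crossing number\/} $c(K)$ of a knot $K$ is the least number of crossings in a diagram of $K$. Two old conjectures describe its behavior under the basic operations on knots. The first says that $c(K\# K')=c(K)+c(K')$ \cite[Problem 1.65]{Kir97}. The second says that a satellite of $K$ with winding number $p$ has at least $p^2c(K)$ crossings; it is a consequence of the conjecture of Freedman and He on the asymptotic crossing number \cite{FH91}, see \cite[Problems 1.67 and 1.68]{Kir97}. For arbitrary knots, Lackenby bounded the crossing number of a sum or a satellite from below, with the loss of a constant factor \cite{Lac09,Lac14}.

Additivity is known within two large classes. One consists of the adequate knots, which include the alternating knots, and the proof uses the Jones and Kauffman polynomials \cite{LT88,Thi88}. The other was found by Diao \cite{Dia04}, and a similar one by Gruber \cite{Gru03}. It consists of the knots with $c=2g+b-1$, where $g$ is the genus and $b$ is the braid index, and it includes the torus knots. However, torus knots with $b\ge 3$ are not adequate, and many alternating knots, such as $5_2$, have $c>2g+b-1$. Thus neither method covers the sum of a torus knot and an alternating knot, and to our knowledge this case has remained open. As for cables, Kalfagianni and McConkey proved the conjectured inequality for adequate companions \cite{KM24}. For any companion, Freedman and He gave the lower bound $p^2(2g(K)-1)$, which is smaller than the conjectured one for every nontrivial torus knot.

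Recently, Himeno \cite{Him25} constructed infinitely many hyperbolic $L$--space knots that are not braid positive. He bounds the degree of the zeroth coefficient HOMFLY polynomial of a positive braid by induction on the skein tree of a square $\sigma_i^2$. He calls a braid sharp when the bound is attained, and follows sharpness through the tree to isolate the top term. We run this argument in HOMFLY homology. There the top term gives a class at the far end of the cube of resolutions, and such a class bounds the crossing number from below.

We say that a positive $n$--braid with $e$ crossings is {\it sharp\/} if the HOMFLY polynomial of its closure has $v$--degree $e+n-1$, the largest value allowed by the Morton--Franks--Williams inequality. For knots, this is weaker than Himeno's condition, which asks the same of the zeroth coefficient alone. A knot is {\it twist positive\/} if it is the closure of $\Delta^2\beta'$, where $\Delta^2$ is the full twist on $n\ge2$ strands and $\beta'$ is a positive braid. Such braids are sharp \cite{FW87}. Nontrivial positive torus knots, and more generally Lorenz knots, are twist positive \cite{BW83}.

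\begin{theorem}\label{thm_sum}
Suppose that each of the knots $K_1,\ldots,K_m$ is adequate, or is the closure of a sharp positive braid, or is the mirror image of such a closure. Then
\[
c(K_1\#\cdots\# K_m)=c(K_1)+\cdots+c(K_m).
\]
\end{theorem}

\begin{corollary}
The crossing number is additive for any connected sum of torus knots, Lorenz knots and alternating knots.
\end{corollary}

Let $K_{p,q}$ be the $(p,q)$--cable of $K$, where $p\ge2$ is the winding number and $q$ is prime to $p$.

\begin{theorem}\label{thm_cable}
If $K$ or its mirror image is twist positive, then $c(K_{p,q})\ge p^2c(K)$ for all $p$ and $q$.
\end{theorem}

The constant is optimal: for a twist positive $K$ and $q=p\,c(K)-1$, the standard diagram of $K_{p,q}$ has $p^2c(K)+p-1$ crossings.

The same homology class decides when a cable is {\it braid positive}, that is, the closure of a positive braid. Krishna showed that $K_{p,\pm1}$ is never braid positive for nontrivial $K$ \cite{Kri25}, and Ito determined which satellites are twist positive \cite{Ito24}.

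\begin{theorem}\label{thm_positive}
Let $K$ be twist positive. Then $K_{p,q}$ is braid positive if and only if $q>p\,c(K)$.
\end{theorem}

We remark that we do not prove either conjecture for all knots. Our method also does not reach every knot in Diao's class, or satellites with arbitrary patterns.

\section{Additivity}
In this section, we prove Theorem \ref{thm_sum}. Khovanov observed that the homological length of his homology is a lower bound for the crossing number, and that it is exact for adequate knots \cite{Kho03}. We use the corresponding length in HOMFLY homology, and show that it is exact for sharp braids as well.

\subsection{HOMFLY homology and its length}
Let $R$ be the polynomial ring over $\Q$ in the $n-1$ simple roots of $S_n$, each of degree $2$, and let $s_i$ be the simple reflections. The shift $M(1)$ lowers degrees by one. Put $B_i=R\otimes_{R^{s_i}}R(1)$. We write tensor products over $R$ by juxtaposition, and $\Hom$ for bimodule maps of all degrees. The Rouquier complexes of the generators are
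\[
F(\sigma_i)=[B_i(-1)\to R],\qquad F(\sigma_i^{-1})=[R\to B_i(1)],
\]
with $R$ in cohomological degree $0$. Their products define a complex $F(\gamma)$ for each $n$--braid $\gamma$, up to homotopy equivalence \cite{Rou06}. Set
\[
\mathcal H^{a,h}(\gamma)=H^h\bigl(\Ext^a_{R\otimes R}(R,F(\gamma))\bigr)\qquad(0\le a\le n-1),
\]
where $\Ext^a$ is applied term by term. This is the reduced HOMFLY homology of the closure \cite{KR08b,Kho07}. When the closure is a knot $K$, it is finite dimensional \cite{Ras15}, and another choice of $\gamma$ only shifts $(a,h)$ by a multiple of $(1,1)$. Hence
\[
S(K)=\{h-a\mid \mathcal H^{a,h}(\gamma)\ne0\},\qquad \omega(K)=\max S(K)-\min S(K)
\]
are knot invariants.

\begin{theorem}[{\cite[Theorems 1 and 2]{Ras15}}]\label{thm_Ras}
For each $N\ge1$, there is a spectral sequence from the reduced HOMFLY homology of a knot to its reduced $\mathfrak{sl}_N$ homology, in which $\mathcal H^{a,h}$ has homological degree $h-a$. It degenerates at the first page when $N$ is large.
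\end{theorem}

In Rasmussen's triple grading $(i,j,k)$, the number $h-a$ is $(k-j)/2$. We denote mirror images by a bar.

\begin{lemma}\label{lem_length}
For knots $K$ and $K'$, the following hold.
\begin{enumerate}
\item $0\in S(K)$ and $S(\overline K)=-S(K)$.
\item $\omega(K)\le c(K)$.
\item $\omega(K\# K')=\omega(K)+\omega(K')$.
\item If $K$ is adequate, then $\omega(K)=c(K)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Theorem \ref{thm_Ras}, $S(K)$ contains every homological degree in which the reduced $\mathfrak{sl}_N$ homology is nonzero, and equals the set of these degrees for large $N$. The reduced $\mathfrak{sl}_1$ homology is $\Q$ in degree $0$, and mirroring dualizes the reduced $\mathfrak{sl}_N$ homology (see \cite{Lew14}). This gives (1).

The $\mathfrak{sl}_N$ homology can be computed from any diagram, not only from a braid \cite{KR08a}. A diagram with $c_+$ positive and $c_-$ negative crossings gives a complex in degrees $-c_+,\ldots,c_-$. This gives (2). The reduced HOMFLY homology of $K\# K'$ is the tensor product of those of $K$ and $K'$ \cite[Section 7]{Ras15}, which gives (3).

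For (4), take $N=2$ and an adequate diagram. In its reduced Khovanov complex over $\Q$, consider the initial resolution with all circles labeled $x$. Every edge of the cube leaving this resolution is a merge, so we have a nonzero cycle in the lowest degree. The same applies to the mirror diagram, so the homology is nonzero at both ends of the cube. Thus $\omega(K)$ is at least the number of crossings of the diagram, and (4) follows from (2).
\end{proof}

\subsection{The top term of a positive braid}
We normalize the HOMFLY polynomial by $v^{-1}P_{L_+}-vP_{L_-}=zP_{L_0}$ and $P_{\rm unknot}=1$. For a positive $n$--braid $\beta$ with $e$ crossings, the polynomial of the closure has $v$--degree at most $e+n-1$ \cite{Mor86,FW87}. Write the coefficient of $v^{e+n-1}$ as $(-z)^{1-n}\tau_\beta(z)$. Thus $\beta$ is sharp if and only if $\tau_\beta\ne0$. A positive word is {\it reduced\/} if it is a reduced word for its permutation. The next lemma is known; see \cite{GM14} and compare \cite[Section 2.2]{Him25}.

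\begin{lemma}\label{lem_tau}
We have $\tau_1=1$, and $\tau_\beta=0$ for a nonempty reduced word $\beta$. For positive words $u$ and $u'$,
\begin{equation}\label{eq_tau}
\tau_{u\sigma_i^2u'}=\tau_{uu'}+z\,\tau_{u\sigma_iu'}.
\end{equation}
Hence $\tau_\beta$ is always a polynomial with nonnegative coefficients.
\end{lemma}
\begin{proof}
The first equality is the value of $P$ on the unlink, and \eqref{eq_tau} is the skein relation. A nonempty reduced word can be rewritten so that its largest generator occurs once. A destabilization then shows that the $v$--degree is at most $e+n-3$. Finally, braid relations change any non-reduced word into the form $u\sigma_i^2u'$, so the last assertion follows by induction on $e$.
\end{proof}

In particular, $u\sigma_i^2u'$ is sharp if and only if $uu'$ or $u\sigma_iu'$ is sharp. This recovers the sharpness of $\Delta^2\beta'$. Indeed, $\Delta^2$ is a word followed by its reverse, so it is obtained from the empty word by inserting squares. It can also be written so as to end in any $\sigma_i$, and it is central, so the letters of $\beta'$ can be added one at a time by doubling a letter.

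We now lift \eqref{eq_tau} to homology. Let $E_i=[R(-1)\to B_i]$, with $B_i$ in cohomological degree $0$. For a positive word $\beta$ with $e$ letters, let $E(\beta)$ be the corresponding product of the $E_i$. This is $F(\overline\beta)$, shifted so that its last term has degree $0$ instead of $e$. Put
\[
H^j(\beta)=H^j\bigl(\Hom(R,E(\beta))\bigr).
\]
It vanishes for $j>0$, and $H^0(\beta)\cong\mathcal H^{0,e}(\overline\beta)$. Each $H^j(\beta)$ has an internal grading, and we write $\dim_T$ for its graded dimension. Let $D(\beta)=\deg\tau_\beta$, with $D(\beta)=-\infty$ if $\tau_\beta=0$.

\begin{lemma}\label{lem_degree_bound}
For a positive $n$--braid $\beta$, the space $H^j(\beta)$ vanishes in internal degrees less than $-D(\beta)-2j$. Moreover,
\begin{equation}\label{eq_euler}
\sum_j(-1)^j\dim_TH^j(\beta)=\frac{\tau_\beta(T^{-1}-T)}{(1-T^2)^{n-1}}.
\end{equation}
\end{lemma}
\begin{proof}
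We use induction on the number of crossings. For the empty word, the complex is $R$. For a nonempty reduced word, $\Hom(R,E(\beta))$ is acyclic by a theorem of Libedinsky and Williamson \cite{LW14}. Both cases agree with Lemma \ref{lem_tau}.

Otherwise we may assume that $\beta=u\sigma_i^2u'$. Put $\beta_0=uu'$ and $\beta_1=u\sigma_iu'$. Since $B_iB_i\cong B_i(1)\oplus B_i(-1)$, Gaussian elimination gives
\[
E_iE_i\simeq[R(-2)\to B_i(-1)\to B_i(1)].
\]
Splitting off the last term gives the first of the distinguished triangles
\[
B_i(1)\to E_iE_i\to E_i(-1)[1],\qquad R\to B_i(1)\to E_i(1),
\]
and the second is the definition of $E_i$. Multiply both by $E(u)$ and $E(u')$, and apply $\Hom(R,-)$. By the long exact sequences, $H^j(\beta)$ has a filtration whose three layers are subquotients of
\begin{equation}\label{eq_layers}
H^j(\beta_0),\qquad H^j(\beta_1)(1),\qquad H^{j+1}(\beta_1)(-1).
\end{equation}
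The triangles also show that the left side of \eqref{eq_euler} satisfies the recursion \eqref{eq_tau} with $z=T^{-1}-T$. This proves \eqref{eq_euler}.

By induction, the three spaces in \eqref{eq_layers} vanish below the degrees
\[
-D(\beta_0)-2j,\qquad -D(\beta_1)-2j-1,\qquad -D(\beta_1)-2(j+1)+1,
\]
respectively. There is no cancellation in \eqref{eq_tau}, so $D(\beta)=\max\{D(\beta_0),D(\beta_1)+1\}$. Hence each of these numbers is at least $-D(\beta)-2j$.
\end{proof}

\subsection{Additivity for sharp braids and adequate knots}

\begin{proposition}\label{prop_sharp}
If a knot $K$ is the closure of a sharp positive braid $\beta$ with $e$ crossings, then $\omega(K)=c(K)=e$.
\end{proposition}
\begin{proof}
The coefficient of $T^{-D(\beta)}$ in \eqref{eq_euler} is the leading coefficient of $\tau_\beta$, which is nonzero. By Lemma \ref{lem_degree_bound}, no $H^j(\beta)$ with $j<0$ contributes in this internal degree. Hence $H^0(\beta)\ne0$, that is, $e\in S(\overline K)$. Lemma \ref{lem_length} now gives $e\le\omega(K)\le c(K)\le e$.
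\end{proof}

The equality $c(K)=e$ also follows from \cite{Dia04,Gru03}. The point of Proposition \ref{prop_sharp} is that it is detected by the same invariant as for adequate knots. For twist positive braids, the extreme class can also be obtained from the Serre duality of \cite{GHMN19}.

\begin{proof}[Proof of Theorem \ref{thm_sum}]
By Lemma \ref{lem_length} and Proposition \ref{prop_sharp}, $\omega(K_i)=c(K_i)$ for every $i$. Therefore
\[
c(K_1\#\cdots\# K_m)\ge\omega(K_1\#\cdots\# K_m)=\sum_i c(K_i).
\]
The opposite inequality follows by joining minimal diagrams.
\end{proof}

\section{Crossing numbers of cables}
In this section, we prove Theorem \ref{thm_cable}. The braids of the cables are not positive in general, so Lemma \ref{lem_degree_bound} does not apply to them. Instead, we follow a single summand of the last term of the complex. A degree bound again shows that it cannot be canceled.

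\subsection{Soergel bimodules}
We recall the facts that we need from \cite{Soe07,EW14,Lus03}. For a word $\underline w$ in the generators of a symmetric group $W$, let $\BS(\underline w)$ be the corresponding product of the $B_i$. Soergel bimodules are the direct summands of sums of shifts of such products. They decompose uniquely into shifts of indecomposables $B_y$ $(y\in W)$, whose classes form the Kazhdan--Lusztig basis. When we speak of summands and split maps, we ignore shifts. Let $m_{u,y,w}$ be the graded multiplicity of $B_w$ in $B_uB_y$.

\begin{enumerate}
\item[(S1)] If $B_y$ is a summand of $\BS(\underline w)$, then $y$ is the product of a subword of $\underline w$. If $\underline w$ is a reduced word for $y$, then $B_y$ occurs exactly once. If $\ell(yy')=\ell(y)+\ell(y')$, then $B_{yy'}$ is a summand of $B_yB_{y'}$.
\item[(S2)] For any Soergel bimodule $Y$, each summand $B_y$ of $B_iY$ satisfies $s_iy<y$.
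\item[(S3)] $\Hom(B_y,B_w)$ vanishes in negative degrees. In degree $0$, it is $\Q$ if $y=w$, and zero otherwise. The bimodules $B_y$ and $B_{y^{-1}}$ are biadjoint.
\end{enumerate}
Let $W'\subset W$ be the symmetric group of an interval, and let $\la$ be Lusztig's function on $W'$. Below, $u$, $y$ and $w$ lie in $W'$.
\begin{enumerate}
\item[(S4)] The exponents of $m_{u,y,w}$ lie in $[-\la(w),\la(w)]$, and $\Hom(B_w,R)$ vanishes in degrees less than $\la(w)$.
\item[(S5)] If $y\le_Lw$ and $y\sim_Rw$ in the cell preorders of $W'$, then $y=w$.
\item[(S6)] If $d'\in W$ is the shortest element of $W'd'$, then $m_{u,yd',wd'}=m_{u,y,w}$.
\end{enumerate}
Here (S4) is the definition of $\la$, together with property P1 of \cite[Chapters 14 and 15]{Lus03} and Soergel's formula for $\Hom$. Statement (S5) follows from properties P4 and P9, because a left cell and a right cell of a symmetric group share at most one element. Statement (S6) follows from \cite[Lemma 9.10]{Lus03}.

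The map in the next lemma is the one attached to a Duflo involution by Mazorchuk and Miemietz \cite{MM11}. We include the short proof.

\begin{lemma}\label{lem_duflo}
For an involution $x\in W'$, there is a homogeneous map $\varepsilon\colon B_x\to R$ of degree at least $\la(x)$ such that $\varepsilon\otimes1\colon B_xB_x\to B_x$ is a split surjection.
\end{lemma}
\begin{proof}
Since $B_x$ is self-adjoint, there is a counit $\mathrm{ev}\colon B_xB_x\to R$, and the identity of $B_x$ factors through $\mathrm{ev}\otimes1\colon B_xB_xB_x\to B_x$. Decompose the first two factors into indecomposables. By (S3), there is a summand $B_y$ of $B_xB_x$ such that the restriction $\varepsilon\colon B_y\to R$ of $\mathrm{ev}$ makes $\varepsilon\otimes1\colon B_yB_x\to B_x$ a split surjection.

As $B_y$ occurs in $B_xB_x$, we have $y\le_Lx$ and $y\le_Rx$. As $B_x$ occurs in $B_yB_x$, we have $x\le_Ry$. Thus $y=x$ by (S5). The bound on the degree follows from (S4).
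\end{proof}

\subsection{The cabled half twist}
Let $W=S_{np}$, and divide the strands into $n$ consecutive bundles of $p$ strands. Let $X_i$ be a reduced positive word that exchanges the $i$-th and $(i+1)$-st bundles and keeps the order inside each. It has $p^2$ letters. Its permutation $x_i$ is an involution in the symmetric group $W_i'$ of these $2p$ strands.

Replacing each $\sigma_i$ by $X_i$ in a word for the half twist $\Delta$ gives a reduced word $\ud$. Its permutation $d$ is the involution that reverses the order of the bundles and keeps the order inside each. Hence
\begin{equation}\label{eq_d}
s_jd>d\quad(1\le j\le p-1),\qquad d=x_id_i'\quad(1\le i\le n-1),
\end{equation}
where $d_i'$ is the shortest element of $W_i'd$.

For a Soergel bimodule $Y$, let $M(Y)$ be the quotient of $\Hom(B_d,Y)$ by the span of the homogeneous maps that are not split injections. This is an additive functor. We have $M(B_d)=\Q$ in degree $0$, and $M(B_y)=0$ for $y\ne d$. Thus $M(Y)$ is the graded multiplicity space of $B_d$ in $Y$.

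\begin{lemma}\label{lem_persist}
For each $i$, there is a map $\varepsilon_i\colon\BS(X_i)\to R$ with the following properties for every Soergel bimodule $Y$.
\begin{enumerate}
\item The map $M(\varepsilon_i\otimes1)\colon M(\BS(X_i)Y)\to M(Y)$ is surjective.
\item If $X'$ is obtained from $X_i$ by deleting one letter, and $\iota\colon\BS(X')\to\BS(X_i)$ is a homogeneous map, then $M(\varepsilon_i\iota\otimes1)\colon M(\BS(X')Y)\to M(Y)$ is zero.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $x=x_i$ and $d'=d_i'$. Let $\varepsilon_i$ be a projection $\pi\colon\BS(X_i)\to B_x$ onto the summand given by (S1), followed by the map $\varepsilon$ of Lemma \ref{lem_duflo}. By additivity, it suffices to treat $Y=B_y$. Since $M(B_y)=0$ for $y\ne d$, we may assume that $Y=B_d$.

The map $\varepsilon\otimes1\colon B_x(B_xB_{d'})\to B_xB_{d'}$ is a split surjection, and $B_d$ is a summand of $B_xB_{d'}$. Therefore $\varepsilon\otimes1\colon B_xB_d\to B_d$ is a split surjection. This proves (1).

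For (2), let $B_u$ be a summand of $\BS(X')$. Then $u\in W_i'$ and $u\ne x$ by (S1). By (S3), the restriction of $\pi\iota$ to $B_u$ is zero or has positive degree as a map $B_u\to B_x$. So the restriction of $\varepsilon_i\iota$ is zero or is a map $B_u\to R$ of degree greater than $\la(x)$. On the other hand, the graded dimension of $M(B_uB_d)$ is $m_{u,d,d}=m_{u,x,x}$ by (S6). By (S4), this space lies in degrees at least $-\la(x)$. Its image in $M(B_d)$ therefore lies in positive degrees, and must vanish.
\end{proof}

\subsection{The lower bound for $K_{p,q}$}

\begin{proposition}\label{prop_cable}
Let $K$ be twist positive, and put $e=c(K)$. If $q<pe$, then $-p^2e\in S(K_{p,q})$.
\end{proposition}
\begin{proof}
After conjugation, $K$ is the closure of an $n$--braid $\Delta\sigma_{i_1}\cdots\sigma_{i_m}\Delta$. This braid has $e$ crossings by Proposition \ref{prop_sharp}, so its blackboard framing is $e$. Hence the mirror image of $K_{p,q}$ is the closure of
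\[
\gamma=\overline{\ud}\cdot\eta\cdot\overline{X_{i_1}\cdots X_{i_m}\ud},\qquad
\eta=(\sigma_{p-1}\cdots\sigma_1)^{pe-q}.
\]
This word has $p^2e$ negative letters, and its positive letters are those of $\eta$. Consider the complex
\[
C=\Hom\bigl(R,\,E(\ud)\,F(\eta)\,E(X_{i_1}\cdots X_{i_m}\ud)\bigr).
\]
It lies in degrees at most $0$, and $H^0(C)\cong\mathcal H^{0,p^2e}(\gamma)$. By Lemma \ref{lem_length}(1), it suffices to show that $H^0(C)\ne0$.

Put $Y=\BS(X_{i_1})\cdots\BS(X_{i_m})\BS(\ud)$, and let $\ud^{\,r}$ be the reverse of the word $\ud$. By adjunction,
\[
C^0=\Hom(R,\BS(\ud)Y)\cong\Hom(\BS(\ud^{\,r}),Y).
\]
Since $d=d^{-1}$, the bimodule $B_d$ is a summand of $\BS(\ud^{\,r})$. Restriction to this summand gives a surjection $\rho\colon C^0\to M(Y)$. Applying $\varepsilon_{i_1},\ldots,\varepsilon_{i_m}$ in turn to the leftmost factor gives
\[
M(Y)\to M\bigl(\BS(X_{i_2})\cdots\BS(X_{i_m})\BS(\ud)\bigr)\to\cdots\to M(\BS(\ud))=\Q.
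\]
These maps are surjective by Lemma \ref{lem_persist}(1). Let $\varphi\colon C^0\to\Q$ be their composite with $\rho$. Then $\varphi\ne0$.

\begin{claim}\label{claim_kill}
The map $\varphi$ vanishes on the image of $C^{-1}$.
\end{claim}
\begin{proof}
The space $C^{-1}$ has one summand for each letter of $\gamma$. A negative letter contributes a map induced by $R\to B_j$, and a positive letter contributes a map induced by $B_j\to R$. There are four cases.

Suppose that the letter lies in the first copy of $\ud$. An element of the image is then a map $\BS(\ud^{\,r})\to Y$ that factors through $\BS(\underline w)$ for a shorter word $\underline w$. Since $M(\BS(\underline w))=0$ by (S1), it is killed by $\rho$.

Suppose that the letter is a $\sigma_j$ in $\eta$. An element of the image factors through $B_jY$. By (S2) and \eqref{eq_d}, $M(B_jY)=0$, so it is killed by $\rho$ again.

Suppose that the letter lies in $X_{i_k}$. The map at this letter commutes with $\varepsilon_{i_1},\ldots,\varepsilon_{i_{k-1}}$, which act on other tensor factors. The image is then killed at the $k$-th step, by Lemma \ref{lem_persist}(2).

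Suppose finally that the letter lies in the last copy of $\ud$. The map at this letter commutes with all of the $\varepsilon_{i_k}$. Thus the composite with $\varphi$ factors through $M(\BS(\underline w))=0$ for a shorter word $\underline w$.
\end{proof}

By Claim \ref{claim_kill}, $\varphi$ induces a nonzero map on $H^0(C)$. This proves the proposition.
\end{proof}

If $K$ is the closure of a positive $n$--braid with $e$ crossings, then $2g(K)-1=e-n$. Schubert's genus formula \cite{Sch53} therefore gives
\begin{equation}\label{eq_genus}
2g(K_{p,q})-1=p(e-n)+(p-1)|q|.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm_cable}]
The mirror image of $K_{p,q}$ is the $(p,-q)$--cable of $\overline K$, so we may assume that $K$ is twist positive on $n$ strands. Put $e=c(K)$, and note that $q\ne pe$. If $q<pe$, then $c(K_{p,q})\ge\omega(K_{p,q})\ge p^2e$ by Proposition \ref{prop_cable} and Lemma \ref{lem_length}.

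Assume that $q>pe$. The bridge index of $K$ is $n$ \cite[Theorem 1.3]{KrM25}. By Schubert's theorem \cite{Sch54}, the bridge index of $K_{p,q}$ is at least $pn$, and hence so is its braid index. Every knot satisfies $c\ge 2g-1+b$, by Seifert's algorithm and Yamada's theorem \cite{Yam87}. Thus \eqref{eq_genus} gives $c(K_{p,q})\ge pe+(p-1)q>p^2e$.
\end{proof}

\section{Braid positivity}
To prove Theorem \ref{thm_positive}, we show that the class in Proposition \ref{prop_cable} lies outside the range allowed for a braid positive knot. The next proposition plays the role that Ito's polynomial criterion \cite{Ito22} plays in \cite{Him25}. Related restrictions on the gradings of braid positive knots were obtained by Borodzik and Manikandan \cite{BM26}.

\begin{proposition}\label{prop_criterion}
If $K$ is a braid positive knot, then $\min S(K)\ge-(2g(K)+b(K)-1)$.
\end{proposition}
\begin{proof}
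Let $K$ be the closure of a positive $n$--braid $\gamma$ with $e$ crossings, and suppose that $\mathcal H^{a,h}(\gamma)\ne0$. We bound $h$ and $a$ separately.

The Hochschild cohomology of each $\BS(\underline w)$ is a finitely generated free $R$--module \cite{Ras15,WW08}. So $A=\Ext^a_{R\otimes R}(R,F(\gamma))$ is a complex of such modules in degrees $-e,\ldots,0$. Its cohomology is finite dimensional, so $A$ is quasi-isomorphic to its local cohomology complex at the maximal graded ideal of $R$. The local cohomology of $R$ is concentrated in degree $n-1$. Hence $A$ has no cohomology in degrees less than $-e+n-1$, and we obtain $h\ge-e+n-1=-2g(K)$.

Since $0\in S(K)$ and $F(\gamma)$ has no terms of positive degree, $\mathcal H^{0,0}(\gamma)\ne0$. Computing with a braid on $b(K)$ strands shows that any two occurring values of $a$ differ by at most $b(K)-1$. Therefore $a\le b(K)-1$, and $h-a\ge-(2g(K)+b(K)-1)$.
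\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_positive}]
Let $K$ be twist positive on $n$ strands, and put $e=c(K)$. The cable $K_{p,q}$ is the closure of the $pn$--braid obtained by replacing each $\sigma_i$ with $X_i$ and appending $(\sigma_1\cdots\sigma_{p-1})^{q-pe}$. This braid is positive if $q>pe$.

If $q<0$, then the cable of the nontrivial fibered knot $K$ is not strongly quasipositive \cite{Hed08}, so it is not braid positive. If $0<q<pe$, then \eqref{eq_genus} and $b(K_{p,q})\le pn$ give
\[
2g(K_{p,q})+b(K_{p,q})-1\le pe+(p-1)q<p^2e.
\]
By Propositions \ref{prop_cable} and \ref{prop_criterion}, $K_{p,q}$ is not braid positive.
\end{proof}

\end{document}
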